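\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\ZL}{\ZZ(\!(1/z)\!)}
\newcommand{\QL}{\QQ(\!(1/z)\!)}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\begin{document}

\title[The critical case of P\'olya's theorem]
{The critical case of P\'olya's rationality theorem
via the Pell--Abel equation}
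\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
G. P\'olya in 1928 (\textit{Math. Ann.} \textbf{99}) proved that a power
series in $1/z$ with integer coefficients is rational if it continues
analytically to the complement of a compact set of capacity less than one.
At capacity one a growth condition is needed. For the unit disc,
D.G. Cantor in 1963 (\textit{Bull. Amer. Math. Soc.} \textbf{69}) showed
that bounded characteristic suffices.
We settle the case of bounded characteristic for an arbitrary compact set
of capacity one. The series is either rational or quadratic. Quadratic series
occur exactly when the set is, up to a polar set, the preimage of $[-2,2]$ or
$[-2i,2i]$ under a monic integer polynomial. The key facts are that the
boundary values lie on two graphs, and that capacity one forces a divisor at
infinity to be torsion.
As an application, we determine the finite unions of real intervals of
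capacity one which carry a measure with infinite support and integer moments.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

An irrational power series with integer coefficients cannot be continued very
far. The precise statement is due to P\'olya \cite{P}. Let $K\subset\CC$ be
compact, with connected complement $\Omega$ in the Riemann sphere, and let
$f\in\ZL$ be the expansion at infinity of a function meromorphic in $\Omega$.
If the logarithmic capacity of $K$ is less than one, then $f$ is rational.
Our subject is the critical case, where the capacity equals one.

We begin with some history. P\'olya's theorem has been extended to adelic
domains by Bertrandias \cite[Ch.~5]{Am}, and to curves of higher genus by Bost
and Chambert-Loir \cite{BCL}. It is the main tool in Dimitrov's proof of the
Schinzel--Zassenhaus conjecture \cite{D}. The holonomy bounds of Calegari,
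Dimitrov and Tang \cite{CDT1} and the pseudoconcave arithmetic surfaces of
Bost and Charles \cite{BCh} belong to the same line of work. In all of these
criteria the hypothesis on the size of the domain is a strict inequality.

When equality holds, lacunary series show that some restriction on growth is
necessary. The classical results concern the unit disc. Carlson \cite{Car}
proved that $f$ is rational if it continues across an arc of the circle, and
Salem \cite{Sa} that it is rational if it stays away from some value near the
circle. Cantor \cite{Can} then showed that it is enough for $f$ to have bounded
characteristic. These arguments use the fact that the conformal coordinate of
$\Omega$ is also an integral coordinate. To our knowledge, the question has
remained open for sets which cannot be reduced to the unit disc by an integral
change of variable, even for a set as simple as an interval of length four.

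We answer it for every compact set of capacity one, with no assumption on
symmetry, smoothness or the number of components. If $f$ has bounded
characteristic in $\Omega$ and is irrational, then there are a monic polynomial
$R\in\ZZ[z]$ and a sign $c=\pm1$ such that
\[
 f\in\QQ\bigl(z,\sqrt{R^2-4c}\,\bigr),\qquad
 K=R^{-1}\bigl(\sqrt c\,[-2,2]\bigr)\cup(\text{a polar set}),
\]
and all these sets do occur (Theorem \ref{thm:main}). Thus Cantor's conclusion
holds except for a countable family of sets, taken up to polar sets. The
exceptions come from hyperelliptic curves on which the Pell--Abel equation is
solvable. The real ones are spectra of periodic Jacobi matrices, and are
familiar from the work of Robinson \cite{R2} and Serre \cite{Se} on conjugate
algebraic integers.

The proof has two parts. First, for topological reasons, $f$ has at most two
boundary values over almost every point of $K$. It therefore satisfies an
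approximate quadratic equation on the boundary, and Minkowski's theorem turns
this into an exact algebraic equation of some degree (Theorem \ref{thm:alg}).
Second, on the resulting curve, a divisor supported at infinity has canonical
height zero. This gives a unit, and a Dirichlet integral attached to the unit
determines both the degree and the set $K$. The sources of the individual
techniques are indicated where they are used.

In the Appendix we apply the result to measures with integer moments and to
spectra of infinite graphs, and compare it with Robinson's problem on intervals
of length four.

\section{The disc and the segment}\label{sec:segment}

In this Section we describe the exceptional sets, starting from the simplest
one.

For the closed unit disc, Cantor's theorem says that $f\in\ZL$ is rational if
it is a quotient of bounded holomorphic functions in $|z|>1$. For $K=[-2,2]$,
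the substitution $z=w+1/w$ identifies $\Omega$ with $|w|>1$, and $\ZL$ with
$\ZZ(\!(1/w)\!)$. So in this case $f$ belongs to
$\QQ(w)=\QQ(z,\sqrt{z^2-4})$. An irrational example is the Catalan series
\[
 1/w=z^{-1}+z^{-3}+2z^{-5}+5z^{-7}+\cdots .
\]
For $[a-2,a+2]$ with $a\notin\ZZ$, the corresponding substitution destroys the
integrality of the coefficients.

More generally, let $R\in\ZZ[z]$ be monic of degree $d\ge1$ and let $c=\pm1$.
Put $I_1=[-2,2]$, $I_{-1}=[-2i,2i]$ and
\[
 E_{R,c}:=R^{-1}(I_c).
\]
This is the set of $z$ for which both roots of
\begin{equation}\label{eq:pell}
 w^2-R(z)\,w+c=0
\end{equation}
have modulus one. Elsewhere exactly one root has modulus greater than one, and
we call it $w(z)$. If we write $R^2-4c=DS^2$ with $D$ squarefree, then $(R,S)$
solves the Pell--Abel equation $R^2-DS^2=4c$.

\begin{proposition}\label{prop:examples}
The set $E_{R,c}$ has connected complement and capacity one, and its Green
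function is $d^{-1}\log|w|$. The function $w$ is irrational and belongs to
$\ZL$. Every element of $\QQ(z,w)$ is a quotient of bounded holomorphic
functions in the complement of $E_{R,c}$.
\end{proposition}

\begin{proof}
Each component of $\CC\setminus E_{R,c}$ is mapped by $R$ onto
$\CC\setminus I_c$, so it is unbounded. Hence there is only one.
The function $d^{-1}\log|w|$ is harmonic there, tends to $0$ at $E_{R,c}$, and
equals $\log|z|+o(1)$ at infinity. This gives the Green function and the
capacity.

The other root $y=R-w$ satisfies $y=(c+y^2)/R$, and iteration shows that
$y\in z^{-1}\ZZ[[1/z]]$. So $w\in\ZL$. If $w$ were rational, it would be a
polynomial dividing $c$, by \eqref{eq:pell}; but it has a pole at infinity.
Finally, $1/w$ and $z/w$ are bounded, and they generate $\QQ(z,w)$.
\end{proof}

\section{The domain $\Omega$ and functions of bounded characteristic}

In this Section we fix the notation and recall the classical facts that we
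need. We write $\cO=\ZZ[i]$. Working over $\cO$ will spare us any symmetry
assumption on $K$.

\subsection{Potential-theoretic setting}
From now on $K\subset\CC$ is a compact set of capacity one whose complement
$\Omega$ in the sphere is connected. The Green function of $\Omega$ with pole
at infinity is
\[
 G(z)=\log|z|+o(1)\qquad(z\to\infty).
\]
Let $\|\cdot\|_K$ be the supremum norm on $K$. We use the following facts
\cite[Ch.~3--5]{Ra}.
\begin{enumerate}
\item[(P1)] There are monic polynomials $T_j$ of degree $j$ such that
$\|T_j\|_K^{1/j}\to1$. Thus $\max_{j<n}\|T_j\|_K=e^{o(n)}$.
\item[(P2)] A polynomial $A$ of degree at most $n$ satisfies
$|A|\le\|A\|_K\,e^{nG}$ in $\Omega$.
\item[(P3)] The Green functions of an exhaustion of $\Omega$ by subdomains
increase to $G$.
\item[(P4)] $G$ tends to $0$ at all points of $\partial\Omega$ outside a polar
set. Removing a relatively closed polar set from a domain leaves it connected.
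\end{enumerate}

\subsection{The covering map and boundary values}\label{sub:cover}
Let $\cN$ be the field of quotients of bounded holomorphic functions in the
unit disc $\DD$. A nonzero $g\in\cN$ has finite radial limits $g^*$ almost
everywhere, and $\log|g^*|$ is integrable. Integrals over the unit circle are
taken with respect to normalized length.

Let $\psi:\DD\to\Omega$ be a universal covering map with $\psi(0)=\infty$. By
Myrberg's theorem \cite[Ch.~XI]{T},
\[
 G\circ\psi=-\log|B|,
\]
where $B$ is the Blaschke product with simple zeros at $\psi^{-1}(\infty)$.
Since $\log|z|-G(z)$ is bounded above, $B\psi$ is bounded. So $\psi\in\cN$.

\begin{definition}
A meromorphic function $f$ in $\Omega$ has \emph{bounded characteristic} if
$f\circ\psi\in\cN$.
\end{definition}

These functions form a field, which contains $z$ and all bounded holomorphic
functions in $\Omega$. It also contains every meromorphic function which omits
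a compact set of positive capacity, by the theorem of Nevanlinna and Frostman
\cite[Ch.~X]{N}.

In Sections \ref{sec:measure} and \ref{sec:alg}, $f$ has bounded characteristic.
Subtracting its polynomial part, we assume $f(\infty)=0$. Write $f^*$ for
$(f\circ\psi)^*$. Let $\nu$ be the distribution of $(\psi^*,f^*)$, a probability
measure on the space $\CC^2$ with coordinates $(z,y)$, and let $\omega$ be the
distribution of $\psi^*$.

A radial limit of $\psi$ cannot lie in $\Omega$, because a path converging in
$\Omega$ lifts to a path converging in $\DD$. So $\omega$ is carried by $K$. It
has no atoms, since $\psi-a$ is a nonzero element of $\cN$ for each $a\in\CC$.
Also
\begin{equation}\label{eq:kappa}
 \kappa:=\int\log(1+|y|)\,d\nu<\infty .
\end{equation}

\section{The boundary measure}\label{sec:measure}

In this Section we prove the two properties of $\nu$ on which the argument
rests. Neither of them uses the integrality of $f$.

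\subsection{Jensen's inequality}

\begin{lemma}\label{lm:jensen}
There is a constant $\tau\ge0$, equal to $0$ if $f$ is bounded, with the
following property. If $F\in\CC[z,y]$ and
$F(z,f(z))=\gamma z^j+O(z^{j-1})$ at infinity, with $j\in\ZZ$ and
$\gamma\ne0$, then
\[
 \log|\gamma|\le\int\log|F|\,d\nu+\tau\deg_yF .
\]
\end{lemma}

\begin{proof}
Write $f\circ\psi=f_1/f_0$ with $f_0,f_1$ bounded and holomorphic. Since
$f(\infty)=0$, we may assume $f_0(0)\neq0$. If $f$ is bounded, take $f_0=1$.
Let $n=\deg_yF$ and
\[
 \Phi=f_0^{\,n}\,B^j\,F(\psi,f\circ\psi).
\]
Choose $r$ such that $|F(z,f)|e^{-jG}$ is bounded for $|z|>r$. Then $\Phi$ is
bounded where $|\psi|>r$. Where $|\psi|\le r$, both $B^j$ and
$f_0^nF(\psi,f\circ\psi)$ are bounded. So $\Phi$ is bounded and holomorphic.

Because the capacity is one, $|\Phi(0)|=|f_0(0)|^n|\gamma|$. Since $|B^*|=1$
almost everywhere, the inequality $\log|\Phi(0)|\le\int\log|\Phi^*|$ gives the
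claim with $\tau=\int\log|f_0^*|-\log|f_0(0)|$.
\end{proof}

\subsection{The two sheets}
The next lemma expresses the known principle that almost every boundary point
of a plane domain has at most two sides; see Bishop \cite{Bi}. We include a
proof.

\begin{lemma}\label{lm:two}
There are Borel functions $\alpha,\beta:K\to\CC$ such that $\nu$ is carried by
the union of their graphs.
\end{lemma}

\begin{proof}
Let $\Theta$ be the set of points of the circle where $\psi^*$ and $f^*$ exist
and are finite. Call $a\in K$ a triple point if $f^*$ takes at least three
values on $\{\zeta\in\Theta:\psi^*(\zeta)=a\}$. We claim that the triple points
form a countable set.

Given a triple point $a$, enclose three such values in disjoint open discs
$D_1,D_2,D_3$ with rational centers and radii. The images under $\psi$ of the
corresponding radii end at $a$, and eventually lie in components $U_j$ of
$f^{-1}(D_j)$. So $a$ is an accessible boundary point of each of the disjoint
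domains $U_1,U_2,U_3$. There are only countably many possible triples
$(U_1,U_2,U_3)$.

Suppose that three distinct points of $K$ were accessible from all three
domains of one triple. In each $U_j$ we could then join an interior point to
these three points by arcs which meet only at that interior point. This would
embed the complete bipartite graph $K_{3,3}$ in the sphere, which is
impossible. The claim follows.

Since $\omega$ has no atoms, we may remove from $\Theta$ the preimage of the
triple points. By Lusin's theorem, almost all of what remains is a countable
union of compact sets on which $\psi^*$ and $f^*$ are continuous. Hence $\nu$
is carried by a $\sigma$-compact subset of $K\times\CC$ with at most two points
over each point of $K$. By the Lusin--Novikov theorem \cite[18.10]{Ke}, a Borel
set with countable fibers is a countable union of Borel graphs. With at most
two points in each fiber, it is therefore contained in two Borel graphs.
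\end{proof}

\begin{proposition}\label{prop:approx}
For every $\delta>0$ there are $p,q\in\CC(z)$ such that
\[
 \int\frac{|y^2+p(z)y+q(z)|}{(1+|y|)^2}\,d\nu<\delta .
\]
\end{proposition}

\begin{proof}
Choose a Borel set $K'\subset K$ with $\omega(K')>1-\delta/2$ on which $\alpha$
and $\beta$ are bounded. Put $p_0=-\alpha-\beta$ and $q_0=\alpha\beta$ on $K'$,
and $p_0=q_0=0$ elsewhere. For these bounded functions the integrand vanishes
$\nu$-almost everywhere over $K'$ and is at most $1$ elsewhere. It is now enough
to approximate $p_0$ and $q_0$ within $\delta/4$ in $L^1(\omega)$ by rational
functions.

By Fubini's theorem, $1/(z-a)\in L^1(\omega)$ for Lebesgue-almost every
$a\in\CC$. If $g\in L^\infty(\omega)$ annihilates all these functions, then the
Cauchy transform of $g\omega$ vanishes almost everywhere. Applying
$\bar\partial$ gives $g\omega=0$. By the Hahn--Banach theorem, these functions
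span a dense subspace.
\end{proof}

\section{Algebraicity of the series}\label{sec:alg}

In this Section we pass from the approximate equation to an exact one. The use
of Minkowski's theorem to construct small integer polynomials goes back to
Hilbert and Fekete \cite{F}. We need it in the following form \cite{Cas}. If a
positive semidefinite Hermitian form on $\CC^M$ has determinant at most
$\Delta$, where $\Delta>0$, then its value at some nonzero point of $\cO^M$ is
at most $2M\Delta^{1/M}$.

\begin{theorem}\label{thm:alg}
If $f\in\ZL$ has bounded characteristic in $\Omega$, then $f$ is algebraic over
$\QQ(z)$.
\end{theorem}

\begin{proof}
Suppose not. For every nonzero $F\in\cO[z,y]$, the series $F(z,f)$ is nonzero
and has coefficients in $\cO$. So Lemma \ref{lm:jensen} gives
\begin{equation}\label{eq:lower}
 \int\log|F|\,d\nu\ge-\tau\deg_yF .
\end{equation}
With $\kappa$ as in \eqref{eq:kappa}, fix $\delta>0$ so small that
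\begin{equation}\label{eq:delta}
 \tfrac14\log\delta+4\kappa+1<-4\tau .
\end{equation}
Take $p,q$ from Proposition \ref{prop:approx}, and put
\[
 \rho=y^2+py+q,\qquad \lambda=1+|y|,\qquad
 \theta=\max\Bigl(1,\frac{|\rho|}{\delta\lambda^2}\Bigr).
\]
Then $\int\log\theta\,d\nu\le1$. Let $b(z)$ be a common denominator of $p$ and
$q$, and let $\ell\ge1$ be an integer with $\deg_z(b\rho)\le\ell$. All these
data stay fixed while an integer $m$ tends to infinity.

Let $N=2\ell m$, and let $\cV$ be the space of complex polynomials
$F=\sum_jF_j(z)y^j$ with $\deg_zF<N$ and $\deg_yF<4m$. Its dimension is
$M=4mN$. We consider two Hermitian forms on $\cV$:
\[
 \|F\|_0^2=\sum_j\int|F_j|^2\,d\omega,\qquad
 \|F\|_1^2=\int|F|^2\lambda^{-8m}\theta^{-2m}\,d\nu .
\]
The first is positive definite, because $\omega$ has no atoms. The
Cauchy--Schwarz inequality gives $\|F\|_1\le\|F\|_0$. Let $\Delta_0$ and
$\Delta_1$ be the determinants of the two forms in the basis of monomials. The
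passage to the basis $T_n(z)y^j$ is unitriangular. Hence, by Hadamard's
inequality and (P1),
\begin{equation}\label{eq:D0}
 \Delta_0^{1/M}\le\max_{n<N}\|T_n\|_K^2=e^{o(m)} .
\end{equation}

Now consider the subspace
\[
 \cW=\{(b\rho)^mC:\ \deg_zC<\ell m,\ \deg_yC<2m\}\subset\cV,
\]
which has dimension $M/4$. We claim that
\begin{equation}\label{eq:small}
 \|F\|_1\le\delta^m\|F\|_0\qquad(F\in\cW).
\end{equation}
Write $F=\rho^mH$ with $H=b^mC$, and fix $z$ with $b(z)\ne0$. Let $\mathrm M$
denote the Mahler measure of a polynomial in $y$. It is multiplicative, and it
is at most the Euclidean norm of the coefficients. Since $\rho$ is monic in
$y$, we have $\mathrm M(\rho)\ge1$. Using $|y-r|\le\lambda\max(1,|r|)$ for each
root $r$ of $H$, we get
\[
 |H(z,y)|\le\lambda^{2m}\,\mathrm M(H)\le\lambda^{2m}\,\mathrm M(F)
 \le\lambda^{2m}\Bigl(\sum_j|F_j(z)|^2\Bigr)^{1/2}.
\]
Together with $|\rho|\le\delta\theta\lambda^2$, this proves \eqref{eq:small}.

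Thus all eigenvalues of the second form relative to the first are at most $1$,
and at least $M/4$ of them are at most $\delta^{2m}$. By \eqref{eq:D0},
\[
 \Delta_1^{1/M}\le\delta^{m/2}e^{o(m)} .
\]
Since $M=e^{o(m)}$, Minkowski's theorem gives a nonzero $F\in\cV$ with
coefficients in $\cO$ and $\|F\|_1\le\delta^{m/4}e^{o(m)}$. By the concavity of
the logarithm,
\[
 \int\log|F|\,d\nu\le\log\|F\|_1+4m\kappa+m
 \le m\bigl(\tfrac14\log\delta+4\kappa+1+o(1)\bigr).
\]
By \eqref{eq:lower}, the left side is at least $-4m\tau$. For large $m$ this
contradicts \eqref{eq:delta}.
\end{proof}

\begin{remark}
We have no control on $\ell$ in terms of $\delta$. None is needed, because at
capacity one the degree in $z$ costs nothing in \eqref{eq:lower}, and only a
subexponential factor in \eqref{eq:D0}.
\end{remark}

\section{Torsion and the Pell--Abel equation}\label{sec:torsion}

In this Section, $f\in\ZL$ is meromorphic in $\Omega$ and algebraic of degree
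$k\ge2$ over $\QQ(z)$. We determine $k$ and $K$.

We multiply $f$ by a nonzero integer polynomial and subtract its polynomial
part. This does not change the field $\QQ(z,f)$, and it lets us assume that $f$
is integral over $\ZZ[z]$ and that $f(\infty)=0$. Then $f$ is holomorphic and
bounded in $\Omega$, so Lemma \ref{lm:jensen} holds with $\tau=0$.

Let $X$ be the smooth projective curve with function field $\QQ(z,f)$. The
embedding of this field in $\QL$ defines a rational point $P$ of $X$, at which
$z$ has a simple pole. In particular $X$ is geometrically irreducible. Let
$D_\infty$ be the polar divisor of $z$, which has degree $k$. The map
$z\mapsto(z,f(z))$ gives a holomorphic section
\[
 s:\Omega\to X(\CC),\qquad z\circ s=\mathrm{id},\qquad s(\infty)=P .
\]

\subsection{The divisor at infinity}
The link between heights of Pad\'e approximations and canonical heights on the
Jacobian is due to Bombieri and Cohen \cite{BCo}. The counting argument below
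is the box principle of Perelli and Zannier, as explained in
\cite[Appendix~B]{CDT2}.

\begin{proposition}\label{prop:torsion}
The class $\xi=[D_\infty-kP]$ has finite order in the Jacobian of $X$.
\end{proposition}

\begin{proof}
We may assume that $X$ has positive genus. Let $\hat h$ be the N\'eron--Tate
height of a symmetric ample class on the Jacobian, and $h$ the absolute
logarithmic Weil height. Then $\hat h$ is a nonnegative quadratic form which
vanishes only on torsion points, and
\begin{equation}\label{eq:height}
 \hat h([Q-P])\le C\bigl(h(z(Q))+1\bigr)\qquad(Q\in X(\overline\QQ));
\end{equation}
see \cite[Part~B]{HS}. Fix $\varepsilon\in(0,1)$ and let $n\to\infty$. The
constants $C$, and those implied by $O$, depend only on $f$ and $K$.

Consider the polynomials $A$ of degree less than $n$ with $\|A\|_K\le e^n$. They
form a symmetric convex body in $\CC^n$, which contains all $\sum_{j<n}x_jT_j$
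with $|x_j|\le e^n/(n\|T_j\|_K)$. By (P1), its volume is at least
$e^{(2-o(1))n^2}$. A symmetric convex body in $\RR^{2n}$ of volume $V$ contains
at least $V/4^n$ integer points \cite[Ch.~III]{Cas}. So there are at least
$e^{(2k-o(1))n^2}$ distinct functions
\[
 \sum_{j<k}A_j(z)f^j,\qquad
 A_j\in\cO[z],\quad\deg A_j<n,\quad\|A_j\|_K\le e^n .
\]

Put $L=\lfloor(k-\varepsilon)n\rfloor$. To each of these functions attach its
coefficients of $z^{n-1},\dots,z^{n-L}$ at infinity, which lie in $\cO$. If two
of the functions have the same coefficients above $z^j$, then their
coefficients of $z^j$ differ by at most $Ce^n$, by Lemma \ref{lm:jensen} applied
to their difference. Hence each coefficient has $O(e^{2n})$ possible values once
the preceding ones are given. The number of possible sequences is therefore at
most $e^{(2(k-\varepsilon)+o(1))n^2}$. For large $n$, two of the functions have
the same sequence. Their difference is a nonzero function
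\[
 F=\sum_{j<k}A_jf^j,\qquad A_j\in\cO[z],\quad \|A_j\|_K\le2e^n,
\]
with $F=O(z^{n-L-1})$ at $P$.

Fix $n_0\ge0$ such that the poles of $1,f,\dots,f^{k-1}$ are bounded by
$n_0D_\infty$. Then
\[
 \dv F=LP+Z-(n+n_0)D_\infty,
\]
where $Z$ is effective of degree $k(n+n_0)-L=\varepsilon n+O(1)$. Counting the
points of $Z$ with multiplicity, we obtain
\begin{equation}\label{eq:sum}
 (n+n_0)\,\xi=\sum_{Q\in Z}[Q-P].
\end{equation}

The finite values $z(Q)$, for $Q\in Z$, are the roots of the norm of $F$ to
$\QQ(i)(z)$, with their multiplicities. This norm is a fixed form of degree $k$
in the $A_j$, with coefficients in $\ZZ[z]$. By (P2), the coefficients of the
$A_j$ are at most $e^{O(n)}$. So the norm is a nonzero polynomial in $\cO[z]$
with Mahler measure at most $e^{O(n)}$, and therefore
$\sum_{Q\in Z}h(z(Q))=O(n)$.

By \eqref{eq:sum}, the Cauchy--Schwarz inequality and \eqref{eq:height},
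\[
 (n+n_0)^2\,\hat h(\xi)\le\deg Z\sum_{Q\in Z}\hat h([Q-P])
 \le\bigl(\varepsilon n+O(1)\bigr)\,Cn .
\]
Thus $\hat h(\xi)\le C\varepsilon$. Since $\varepsilon$ is arbitrary,
$\hat h(\xi)=0$.
\end{proof}

\subsection{The unit}
Let $d$ be the order of $\xi$. There is a unique $w\in\QQ(X)$ with
\[
 \dv w=d\,(D_\infty-kP),\qquad
 w=z^{(k-1)d}\bigl(1+O(1/z)\bigr)\ \text{ at }P .
\]
Its only pole is $P$, and it vanishes at the other points over infinity. It has
no zero or pole over finite $z$. So its characteristic polynomial over $\QQ(z)$
has the form
\begin{equation}\label{eq:char}
 y^k-R_1y^{k-1}+\dots+(-1)^kR_k,\qquad R_j\in\QQ[z],\quad R_k=c\in\QQ^\times .
\end{equation}

\begin{lemma}\label{lm:integral}
All the $R_j$ belong to $\ZZ[z]$. In particular $|c|\ge1$.
\end{lemma}

\begin{proof}
We first show that the expansion of $w$ at $P$ lies in $\ZL$. Put $x=1/z$ and
$U=x^{(k-1)d}w\in1+x\QQ[[x]]$. Since $w\in\QQ(z)[f]$, the series $U$ is the
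quotient of an element of $\ZZ[[x]]$ by a polynomial. So, for each prime $p$,
it is meromorphic in the open unit disc of $\CC_p$, with finitely many poles.
By \eqref{eq:char} it has no zero or pole for $0<|x|_p<1$, and it has none at
$x=0$. Thus $U$ converges in this disc and does not vanish there. Its Newton
polygon shows that its coefficients are $p$-integral. Hence $w\in\ZL$.

Let $e_j\in\QL$ be the elementary symmetric functions of the other $k-1$ roots
of \eqref{eq:char}, with $e_0=1$ and $e_k=0$. These roots tend to $0$ at
infinity, so $e_j=O(1/z)$ for $j\ge1$. From
\[
 R_j=w\,e_{j-1}+e_j
\]
we see that $R_j$ is the polynomial part of $we_{j-1}$. By induction on $j$, we
get $R_j\in\ZZ[z]$ and $e_j\in\ZL$.
\end{proof}

\subsection{The Dirichlet integral}
The computation below is the archimedean part of a Hodge-index argument, in the
spirit of \cite{BCL}. For $k=2$ it is also related to Stahl's description of
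sets of minimal capacity \cite{St}.

\begin{proposition}\label{prop:energy}
We have $k=2$, $c=\pm1$, and $|w\circ s|=e^{dG}$ in $\Omega$.
\end{proposition}

\begin{proof}
Let $\Omega'\Subset\Omega$ be a domain containing $\infty$, whose boundary is
smooth and avoids the branch values of $z:X\to\mathbb P^1$. Let
$G'=\log|z|-t+o(1)$ be its Green function, extended by zero. Let $\sigma$ be its
harmonic measure at infinity, so that $\Delta G'=2\pi\sigma$ in $\CC$. Define
$\widetilde G$ on $X(\CC)$ to be $G'\circ z$ on the open set $s(\Omega)$ and $0$
elsewhere, and put
\[
 \varphi=\frac1d\log|w|-k\,\widetilde G+G'\circ z .
\]
The logarithmic singularities cancel at every point over infinity, and
$\varphi(P)=(k-1)t$. So $\varphi$ is a Lipschitz function on $X(\CC)$, and
\[
 \Delta\varphi=2\pi\,(z^*\sigma-k\,s_*\sigma),
\]
where $z^*\sigma$ is the sum of the lifts of $\sigma$ to the $k$ sheets.

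Over $\partial\Omega'$ we have $\varphi=d^{-1}\log|w|$, and the product of the
values of $w$ on a fiber is $c$. Hence
$\int\varphi\,d(z^*\sigma)=d^{-1}\log|c|$. Since $\varphi\circ s$ is harmonic in
$\Omega'$, we also have $\int\varphi\,d(s_*\sigma)=\varphi(P)$. Integration by
parts gives
\begin{equation}\label{eq:energy}
 \frac1{2\pi}\int_{X(\CC)}|\nabla\varphi|^2
 =k(k-1)\,t-\frac1d\log|c| .
\end{equation}

Now let $\Omega'$ exhaust $\Omega$. By (P3), the harmonic functions $G-G'$ tend
to $0$ locally uniformly in $\Omega$. So do their gradients, and
$t=(G-G')(\infty)\to0$. Since $|c|\ge1$, equation \eqref{eq:energy} forces
$|c|=1$, and the Dirichlet integrals tend to $0$. The limit of the functions
$\varphi$ is therefore locally constant on $z^{-1}(\Omega)$. On $s(\Omega)$ this
says
\begin{equation}\label{eq:green}
 d^{-1}\log|w\circ s|=(k-1)\,G,
\end{equation}
the constant being $0$ at infinity. On the rest of $z^{-1}(\Omega)$ it says that
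$d^{-1}\log|w|+G\circ z$ is locally constant.

Take a small disc in $\Omega\cap\CC$ without branch values, and let
$w_1=w\circ s,w_2,\dots,w_k$ be the branches of $w$ over it. For $j\ne1$, the
holomorphic function $w_1w_j^{k-1}$ has constant modulus, so it is constant.
Continue these relations along a loop which carries the first sheet to the
second. We find that $w_2w_j^{k-1}$ is constant for $j\ne2$. In particular, both
$w_1w_2^{k-1}$ and $w_2w_1^{k-1}$ are constant, and hence so is
$w_1^{(k-1)^2-1}$. Since $w$ is not constant, $k=2$. The last assertion is now
\eqref{eq:green}.
\end{proof}

\subsection{The classification}
We can now state the main result.

\begin{theorem}\label{thm:main}
Let $K\subset\CC$ be a compact set of capacity one, with connected complement
$\Omega$ in the sphere. Let $f\in\ZL$ be the expansion of an irrational function
of bounded characteristic in $\Omega$. Then there are a nonconstant monic
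polynomial $R\in\ZZ[z]$ and a sign $c=\pm1$ such that
\begin{enumerate}
\item $f\in\QQ\bigl(z,\sqrt{R^2-4c}\,\bigr)$;
\item $K$ is the union of $E_{R,c}$ and a polar set.
\end{enumerate}
Conversely, if $K$ has the form {\rm(2)}, then there is an irrational series in
$\ZZ[[1/z]]$ which is holomorphic and bounded in $\Omega$.
\end{theorem}

\begin{proof}
By Theorem \ref{thm:alg}, $f$ is algebraic, and by Proposition
\ref{prop:energy} it is quadratic. By Lemma \ref{lm:integral} and Proposition
\ref{prop:energy}, the unit $w$ satisfies \eqref{eq:pell} with $c=\pm1$ and with
$R=R_1\in\ZZ[z]$ monic of degree $d$. As $w$ is irrational, it generates the
field $\QQ(z,f)$. This proves (1).

Since $|w\circ s|=e^{dG}>1$, the domain $\Omega$ is contained in the complement
$\Omega_0$ of $E_{R,c}$. At a point of $\Sigma=\partial\Omega\cap\Omega_0$, the
function $G$ tends to the value of the Green function of $\Omega_0$, which is
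positive. By (P4), $\Sigma$ is polar and $\Omega_0\setminus\Sigma$ is connected.
Since $\Omega$ is open and closed in $\Omega_0\setminus\Sigma$, the two sets
coincide. This proves (2).

For the converse take $1/w$, by Proposition \ref{prop:examples}.
\end{proof}

\begin{corollary}\label{cor:main}
Let $K$ and $\Omega$ be as in Theorem \ref{thm:main}, and let $f\in\ZL$ be
meromorphic in $\Omega$.
\begin{enumerate}
\item If $K$ has an interior point or is totally disconnected, and $f$ has
bounded characteristic, then $f$ is rational.
\item If $f$ is algebraic, then its degree is at most two.
\item If $f$ is transcendental, then it omits no compact set of positive
capacity.
\end{enumerate}
\end{corollary}

\begin{proof}
A set of the form (2) in Theorem \ref{thm:main} has area zero and contains an
arc, which gives (1). Statement (2) is contained in Proposition
\ref{prop:energy}. Statement (3) follows from Theorem \ref{thm:alg} and the
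Nevanlinna--Frostman theorem recalled in Section \ref{sub:cover}.
\end{proof}

\begin{example}
For the unit disc, Corollary \ref{cor:main}(1) is Cantor's theorem. It applies
equally to a disc of radius one with any center, to the Mandelbrot set, and to
any totally disconnected Julia set of a monic polynomial.

The growth condition cannot be dropped. For $K=E_{R,c}$, the series
$\sum_{n\ge1}\pm w^{-n!}$ have integer coefficients and are holomorphic in
$\Omega$. There are uncountably many of them, so some are transcendental.
\end{example}

\appendix
\section{Integer moments and Robinson's problem}

A real interval of length less than four contains only finitely many complete
sets of conjugate algebraic integers. Robinson \cite{R1} showed that an interval
of length greater than four contains infinitely many, and he extended this to
finite unions of intervals of capacity greater than one \cite{R2}. He left open
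the case of length exactly four with non-integer endpoints.

A set of conjugate algebraic integers carries a counting measure whose moments
are integers. It is therefore natural to ask the same question for one measure
with integer moments and infinite support. Theorem \ref{thm:main} answers it.

\begin{theorem}\label{thm:moments}
Let $E\subset\RR$ be a finite union of nondegenerate compact intervals, of
capacity one. The following are equivalent.
\begin{enumerate}
\item There is a finite signed measure $\mu$ on $\RR$, whose support is infinite
and lies in $E$ apart from finitely many points, with $\int x^n\,d\mu\in\ZZ$ for
all $n\ge0$.
\item $E=R^{-1}([-2,2])$ for a monic $R\in\ZZ[z]$, the preimage being taken in
$\CC$.
\end{enumerate}
If they hold, $\mu$ can be chosen positive. Moreover, every $\mu$ as in {\rm(1)}
is the sum of finitely many atoms and an absolutely continuous measure whose
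density is nonzero almost everywhere on $E$.

For $E=[a-2,a+2]$, the conditions hold if and only if $a\in\ZZ$.
\end{theorem}

\begin{proof}
Assume (1), and let $f(z)=\int d\mu(x)/(z-x)$. Then $f\in\ZL$, and $f$ is
irrational by the Stieltjes inversion formula. We check that it has bounded
characteristic outside $E$. Atoms outside $E$ contribute rational functions. By
linearity, it is then enough to treat a nonzero positive measure $\mu_0$ on one
interval $[a-2r,a+2r]$. Put $z=a+r(v+1/v)$ with $|v|<1$, and
$x=a+2r\cos\phi$. Then
\[
 r\Bigl(\frac1v-v\Bigr)\int\frac{d\mu_0(x)}{z-x}
 =\frac12\int\Bigl(\frac{1+ve^{i\phi}}{1-ve^{i\phi}}
   +\frac{1+ve^{-i\phi}}{1-ve^{-i\phi}}\Bigr)d\mu_0(x).
\]
The right side has positive real part and $v$ is bounded. So the Cauchy
transform of $\mu_0$ is a quotient of bounded functions.

By Theorem \ref{thm:main}, $E$ is the union of some $E_{R,c}$ and a polar set.
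The difference $E\setminus E_{R,c}$ is polar and relatively open in $E$, so it
is empty. Also $c=1$, because $I_c=R(E)$ is real. This proves (2). Furthermore,
$f=A_0+A_1\sqrt{R^2-4}$ with $A_0,A_1\in\QQ(z)$ and $A_1\ne0$. By Stieltjes
inversion, outside a finite set $\mu$ has density
$\pm\pi^{-1}A_1\sqrt{4-R^2}$ on $E$.

Conversely, assume (2), and let $w$ be as in Section \ref{sec:segment}. The
equilibrium measure of $E$, multiplied by $d=\deg R$, has Cauchy transform
$w'/w$. This lies in $\ZL$, since $w\in\ZL$ has leading coefficient $1$.

Finally, let $E=[a-2,a+2]$. If $a\in\ZZ$, take $R=z-a$. If (2) holds, put
$z=a+v+1/v$ with $|v|<1$. Comparing Green functions gives $w=v^{-d}$, so
$R=v^d+v^{-d}$. Its roots are $a+2\cos\frac{(2j-1)\pi}{2d}$ for $1\le j\le d$.
They are algebraic integers, so $a$ is one too. Their sum $da$ is rational, and
hence $a\in\ZZ$.
\end{proof}

\begin{corollary}\label{cor:graph}
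Let $E$ be as in Theorem \ref{thm:moments}. Suppose that the adjacency operator
$\mathsf A$ of an infinite connected graph of bounded degree has its spectrum in
$E$, apart from finitely many points. Then $E=R^{-1}([-2,2])$ for a monic
$R\in\ZZ[z]$. The absolutely continuous spectrum of $\mathsf A$ is all of $E$,
and there is no singular continuous spectrum.
\end{corollary}

\begin{proof}
The moments of the spectral measure at a vertex $o$ count closed walks, so they
are integers. The vectors $\mathsf A^n\delta_o$ are linearly independent, since
the support of the $n$-th reaches distance exactly $n$ from $o$. So the measure
has infinite support. Apply Theorem \ref{thm:moments} at each vertex.
\end{proof}

\begin{remark}
Corollary \ref{cor:graph} does not extend to all compact sets of capacity one.
Koll\'ar and Sarnak \cite{KS} describe a totally disconnected set of capacity
one which contains the spectra of infinitely many finite connected cubic graphs.
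It therefore contains the spectrum of an infinite rooted limit of these graphs.
By Corollary \ref{cor:main}(1), the Cauchy transforms of the spectral measures
of this limit do not have bounded characteristic.

Theorem \ref{thm:moments} does not settle Robinson's original problem. There the
total masses of the measures are unbounded, and we obtain no single function of
bounded characteristic.
\end{remark}

\end{document}
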